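\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,fullpage}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{\bf{Remark}}[section]

\newcommand{\bb}{\mathbb}
\newcommand{\cl}{\mathcal}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\title{Hermite processes of every order as scaling limits of a long-range rotator chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove central and non-central limit theorems for the ferromagnetic XY chain with couplings $|x-y|^{-1-\alpha}$, $0<\alpha<1$, at every temperature with positive spontaneous magnetization. Each polynomial local observable has a rank $p$, defined by the response of its mean to a rotation of all spins. Its normalized partial sums converge to the Hermite process of order $p$ if $p(1-\alpha)<1$, and to a multiple of Brownian motion if $p(1-\alpha)>1$. Every Hermite process arises in this way. The proof rests on a Poincar\'e inequality for the ordered phase, which we derive from the Lee--Yang theorem.
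\end{abstract}

\textbf{MSC Classification (2020)}: 60G18, 60F17, 82B20.

\section{Introduction}

Hermite processes entered probability theory through the non-central limit theorems of Rosenblatt \cite{Ros}, Taqqu \cite{T75,T79} and Dobrushin and Major \cite{DM}. There is one for each \emph{order} $p\ge1$ and each \emph{memory parameter} $\alpha\in(1-1/p,1)$, namely
\begin{equation}\label{eq:herm}
Z_p(t)=a_{p,\alpha}\int_{\bb R^p}'\Big(\int_0^t\prod_{j=1}^p(s-x_j)_+^{\alpha/2-1}ds\Big)W(dx_1)\cdots W(dx_p),\quad t\ge0 .
\end{equation}
Here $W$ is Gaussian white noise, the integral is a multiple Wiener--It\^o integral, and $a_{p,\alpha}>0$ makes $\Var Z_p(1)=1$. The process has stationary increments and is self-similar with index
\[
H_p=1-p(1-\alpha)/2 .
\]
It is fractional Brownian motion for $p=1$ and the Rosenblatt process for $p=2$.

The basic limit theorem is a dichotomy. Take a stationary Gaussian sequence whose covariance decays like $|x|^{\alpha-1}$, and apply a function of Hermite rank $p$. The normalized partial sums converge to $Z_p$ if $p(1-\alpha)<1$ \cite{DM,T79}, and to Brownian motion if $p(1-\alpha)>1$ \cite{BM83}. Hermite limits have also been obtained from linear processes \cite{Sur,HH} and from independent particles \cite{Tre}. Bai \cite{Bai} represented $Z_p$ through intersections of $p$ stable regenerative sets, and pointed to further mechanisms that may produce it; see also \cite{Bai2}. In all these settings a Gaussian or independent noise is part of the model, and an expansion in this noise is the main tool.

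One of the original aims of the subject was to describe the large-scale limits of Gibbs measures \cite{Sin,Dob}, where no such noise is given. Bleher and Major \cite{BM84,BM88} carried this out for Dyson's \emph{hierarchical} vector model at low temperature. In a range of parameters, they found that the spin component along the magnetization converges to a quadratic functional of a Gaussian field. The same picture is expected for translation-invariant models, but the results we know of there are much more limited. Dunlop and Newman \cite{DN} bounded the longitudinal correlation from below in terms of the square of the transverse one. Newman and Wu \cite{NW} obtained a Gaussian limit for the XY model when the temperature tends to zero with the mesh. For the low-temperature Villain model in dimension $d\ge3$, Dario and Wu \cite{DW1,DW2} found the transverse asymptotics and bounded the longitudinal correlation.

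Here we prove the dichotomy, for all orders, in a translation-invariant Gibbs measure with pair interactions. The model is the XY chain with couplings $|x-y|^{-1-\alpha}$, and the result (Theorem \ref{Thm:main}) holds throughout its ordered phase. The Hermite rank is replaced by the order to which the mean of an observable reacts to a global rotation of the spins. The noise $W$ in \eqref{eq:herm} appears only in the limit.

The main step is a Poincar\'e inequality (Theorem \ref{Thm:poinc}), which takes the place of the chaos expansion. To prove it, we observe block averages of the spins through Gaussian noise. Given the observation, the chain is a ferromagnet in a positive field. Using the Lee--Yang theorem, we show that the observation has a log-concave law in polar coordinates, outside an event of negligible probability. Splitting a measure into a well-mixing part and a log-concave coarse part is an idea of \cite{GOVW,BB}. That zero-freeness controls covariances is also well known; see \cite{FR,CLV}. The iteration in Section \ref{Sec:clt} is Widman's hole-filling device \cite{Wid}.

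Section \ref{Sec:prelim} defines the model and recalls the classical results we use. The theorems are stated in Section \ref{Sec:main} and proved in Section \ref{Sec:pf}.

\section{Preliminaries}\label{Sec:prelim}

\subsection{The Gaussian non-central limit theorem}

Let $\He_p(x;v)$ be the monic Hermite polynomial of degree $p$ for the law $N(0,v)$, so that $\He_p'=p\He_{p-1}$. For $\gamma>0$, let $(\xi_j)$ be the centered Gaussian sequence with
\begin{equation}\label{eq:xi}
\E\,\xi_i\xi_j=\gamma\int_i^{i+1}\!\!\int_j^{j+1}|s-t|^{\alpha-1}ds\,dt .
\end{equation}
By \cite{DM,T79}, if $p(1-\alpha)<1$, then as $\lambda\to\infty$,
\begin{equation}\label{eq:DMT}
\frac{\lambda^{-H_p}}{p!}\sum_{0\le j<\lfloor\lambda t\rfloor}\He_p(\xi_j;\E\xi_0^2)\longrightarrow \kappa_pZ_p(t),\qquad
\kappa_p=\Big(\frac{\gamma^p}{p!\,H_p(2H_p-1)}\Big)^{1/2},
\end{equation}
in finite-dimensional distributions. The convergence is joint in $p$, with the same $W$ for all orders \cite{BT}.

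\subsection{The rotator chain}\label{Sec:model}

Fix $\alpha\in(0,1)$ and $\beta>0$. (Our $\alpha$ is the memory parameter called $\beta$ in \cite{Bai}.) Each site $x\in\bb Z$ carries a spin $S_x=(\cos\theta_x,\sin\theta_x)$. Put $\ee=(1,0)$ and $J_{xy}=|x-y|^{-1-\alpha}$. Superscripts $1,2$ on a vector denote its components.

For $h\ge0$, the \emph{plus measure} in a finite set freezes the spins outside the set at $\ee$. Its density with respect to uniform measure is proportional to
\[
\exp\Big(\beta\sum_{x<y}J_{xy}S_x\cdot S_y+h\sum_x\cos\theta_x\Big),
\]
where constant terms are omitted. By Ginibre's inequalities \cite{Gin}, the expectation of $\cos(a\cdot\theta)$, for an integer vector $a$, increases with the couplings, with $h$, and when more spins are frozen. Hence the plus measures converge to a Gibbs measure $\mu_h$. It is invariant under translations and under $\theta\mapsto-\theta$, and $\mu_h\to\mu:=\mu_0$ weakly as $h\downarrow0$.

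We write $\la\cdot\ra$ for expectation under $\mu$ and $\|\cdot\|_q$ for the $L^q$ norm. The \emph{spontaneous magnetization} is
\[
m=\la\cos\theta_0\ra .
\]
It is positive for large $\beta$ \cite{KP,FILS}. Freezing all spins outside two large intervals centered at $0$ and $x$ gives
\begin{equation}\label{eq:cluster}
\limsup_{|x|\to\infty}\la S_0\cdot S_x\ra\le m^2 .
\end{equation}

A \emph{polynomial} of degree at most $D$ is a sum $F=\sum_ac_ae^{ia\cdot\theta}$ over integer vectors with $\sum_x|a_x|\le D$, such that $\|F\|:=\sum_a|c_a|<\infty$. Its \emph{influence} is $\sup_x\sum_{a:\,a_x\ne0}|c_a|$. A \emph{local observable} is a real polynomial $f$ with finitely many terms. For a finite $I\subset\bb Z$ we put $f(I)=\sum_{x\in I}f(\theta_{x+\cdot})$.

\begin{Def}
The \emph{response} of a local observable $f$ is $g_f(s)=\la f((\theta_x+s)_{x\in\bb Z})\ra$, $s\in\bb R$. The \emph{rank} of $f$ is the least $p\ge1$ with $g_f^{(p)}(0)\neq0$. It is $\infty$ if $g_f$ is constant.
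\end{Def}

For $u\in\ell^1(\bb Z)$ let $\partial_u=\sum_xu_x\,\partial/\partial\theta_x$, and write $\partial_I$ when $u=1_I$. Set
\[
T(u)=\beta\sum_{x<y}J_{xy}(u_x-u_y)\sin(\theta_x-\theta_y),\qquad \cl E(u)=\sum_{x<y}J_{xy}(u_x-u_y)^2 .
\]
Integration by parts in the Gibbs property gives the Ward identity for smooth functions $F$ of polynomials:
\begin{equation}\label{eq:ward}
\la\partial_uF\ra=\la T(u)F\ra .
\end{equation}
For an interval $I$ and a constant $C=C(\alpha,\beta)$, we also have
\begin{equation}\label{eq:T}
\partial_uT(u)=\beta\sum_{x<y}J_{xy}(u_x-u_y)^2\cos(\theta_x-\theta_y)\le\beta\cl E(u),\qquad \|T(1_I)\|\le C|I|^{1-\alpha}.
\end{equation}

The form $\cl E$ belongs to the operator $(\cl Lu)_x=\sum_yJ_{xy}(u_x-u_y)$. Its symbol $\omega(k)$ is comparable to $|k|^\alpha$ on $[-\pi,\pi]$, and $\omega(k)\sim|k|^\alpha\int_{\bb R}(1-\cos t)|t|^{-1-\alpha}dt$ as $k\to0$. The dual form is
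\[
\cl G(w)=\frac1{2\pi}\int_{-\pi}^\pi\frac{|\hat w(k)|^2}{\omega(k)}dk=\sup_{u\in\ell^2}\big(2u\cdot w-\cl E(u)\big).
\]
Rescaling $k$ and evaluating the resulting integral gives
\begin{equation}\label{eq:green}
\cl G(1_{[0,n)})\sim\frac{\tan(\pi\alpha/2)}{\pi(1+\alpha)}\,n^{1+\alpha},\qquad n\to\infty .
\end{equation}

\subsection{Three classical tools}

Index the functions $\chi_r=e^{\pm i\theta_x}$ by $r=(x,\pm)$. A field term $\sum_xh_x\cdot S_x$ equals $\sum_rz_r\chi_r$ with $z_{x,\pm}=(h^1_x\mp ih^2_x)/2$.

\medskip\noindent\emph{Lee--Yang theorem} \cite[Section 4]{LS}. For finitely many sites and couplings $K_{xy}\ge0$,
\begin{equation}\label{eq:LY}
\int\exp\Big(\sum_{x<y}K_{xy}S_x\cdot S_y+\sum_rz_r\chi_r\Big)d\theta\ne0\quad\text{if }\re z_r>0\text{ for all }r .
\end{equation}
In terms of complex fields, the condition is $\re h_x^1>|\operatorname{Im}h_x^2|$.

\medskip\noindent\emph{Gaussian domination} \cite{FILS,Bis}. Consider the model on a ring of even length, with periodized couplings and a uniform field $h\ge0$. For every $\bb R^2$-valued $v$, with $\cl L$ and $\cl E$ taken on the ring,
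\begin{equation}\label{eq:GD}
\E\exp\Big(\sum_x(\cl Lv)_x\cdot S_x\Big)\le\exp\Big(\frac{\cl E(v^1)+\cl E(v^2)}{2\beta}\Big).
\end{equation}

\noindent\emph{Brascamp--Lieb inequality} \cite{BL}. Suppose a probability measure on a convex set has density $e^{-U}$, with $\nabla^2U\ge\Gamma^{-1}$ for a fixed positive definite matrix $\Gamma$. Then $\Var\,\Phi\le\E[\nabla\Phi\cdot\Gamma\nabla\Phi]$. Applying this also to $(\Phi-\E\Phi)^2$ gives, with an absolute constant,
\begin{equation}\label{eq:BL}
\|\Phi-\E\Phi\|_q^2\le C\|\nabla\Phi\cdot\Gamma\nabla\Phi\|_{q/2},\qquad q\in\{2,4\}.
\end{equation}

\section{Main results}\label{Sec:main}

From now on we assume $m>0$, and in \eqref{eq:xi} and \eqref{eq:DMT} we take
\[
\gamma=\frac{\alpha\tan(\pi\alpha/2)}{2\pi\beta m^2}.
\]

\begin{Thm}\label{Thm:main}
Let $0<\alpha<1$, and let $\beta$ be any inverse temperature with $m>0$. Let $f$ be a local observable with $\la f\ra=0$ and rank $p\in\{1,2,\dots,\infty\}$.
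\begin{enumerate}[(a)]
\item If $p(1-\alpha)<1$, then as $n\to\infty$,
\[
n^{-H_p}f\big([0,\lfloor nt\rfloor)\big)\Rightarrow g_f^{(p)}(0)\,\kappa_p\,Z_p(t)\quad\text{in }D[0,1].
\]
The convergence is joint for finitely many such observables, of possibly different ranks, with a common noise $W$ in \eqref{eq:herm}.
\item If $p(1-\alpha)>1$, then $\sigma_f^2=\lim_nn^{-1}\la f([0,n))^2\ra$ exists and is finite, and
\[
n^{-1/2}f\big([0,\lfloor nt\rfloor)\big)\Rightarrow\sigma_fB(t)\quad\text{in }D[0,1],
\]
where $B$ is a standard Brownian motion.
\item If $p(1-\alpha)=1$, then $\la f([0,n))^2\ra\le Cn(\log n)^C$ for $n\ge2$.
\end{enumerate}
\end{Thm}

A \emph{dyadic interval} is a set $[j2^k,(j+1)2^k)\cap\bb Z$ with $j\in\bb Z$ and $k\ge0$.

\begin{Thm}\label{Thm:poinc}
Suppose $m>0$. For each $D$ there is $C=C(\alpha,\beta,D)$ with the following property. Let $N\ge2$ be a power of two. Let $F$ be a real polynomial in the spins of $[0,N)$, of degree at most $D$ and influence at most $1$. Then for $q\in\{2,4\}$,
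\[
\|F-\la F\ra\|_q^2\le C\sum_{I\subset[0,N)\text{ dyadic}}|I|^{\alpha-1}\|\partial_IF\|_q^2+CN(\log N)^C .
\]
\end{Thm}

\begin{Rem}
The observable $\sin\theta_0$ has rank $1$, and $\cos\theta_0-m$ has rank $2$. With $m_2=\la\cos2\theta_0\ra$, the observable $m\sin2\theta_0-2m_2\sin\theta_0$ has rank $3$ whenever $m_2\ne0$. Rotation-invariant observables, such as $\cos(\theta_0-\theta_1)$, have rank $\infty$.

Every rank occurs. By Lemma \ref{Lem:subg} below, the mean of $(n^{-1}\sum_{0\le x<n}e^{i\theta_x})^k$ tends to $m^k\neq0$, and a rotation by $s$ multiplies this polynomial by $e^{iks}$. So every real trigonometric polynomial, for instance $\sin^ps$, is the response of some local observable. Thus \emph{every} Hermite process is a limit in Theorem \ref{Thm:main}(a).
\end{Rem}

\begin{Rem}
The condition in (a) is $\alpha>1-1/p$. This is the range in which $p$ independent stationary $\alpha$-stable regenerative sets intersect, and the limit then has the local time representation of \cite[Theorem 3.1]{Bai}.
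\end{Rem}

\begin{Rem}
We do not identify the limit in the borderline case (c), and we treat only polynomial observables. The constant $\sigma_f$ can vanish, as it does for $f=\sin\theta_1-\sin\theta_0$.
\end{Rem}

\section{Proofs}\label{Sec:pf}

The constants $c,C>0$ may depend on $\alpha$, $\beta$, the degrees involved and the observable $f$. They never depend on the lengths of intervals.

\subsection{Consequences of the Lee--Yang theorem}

Call a probability measure $\nu$ \emph{admissible}, with field $h$, if
\[
\frac{d\nu}{d\mu}\propto\exp\Big(-\sum_{x<y}\Delta_{xy}S_x\cdot S_y+\sum_xh_x\cdot S_x\Big),
\]
where $0\le\Delta_{xy}\le\beta J_{xy}$, $\sum\Delta_{xy}<\infty$, and $h:\bb Z\to\bb R^2$ is finitely supported with $h_x^1\ge0$. Such a measure is a weak limit of finite ferromagnets whose fields have first components at least $h^1_x$. For a finitely supported complex $z$, put
\[
\nu_z(O)=\nu(Oe^{\sum z_r\chi_r})\big/\nu(e^{\sum z_r\chi_r}).
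\]

\begin{Lem}\label{Lem:bounded}
Let $\nu$ be admissible, or a finite ferromagnet with real fields satisfying $h_x^1\ge0$. If $|z_{x,\pm}|\le h_x^1/4$ for all $x$, then $\nu_z$ is well defined, and $|\nu_z(O)|\le7^D\|O\|$ for every polynomial $O$ of degree at most $D$.
\end{Lem}

Note that no field is needed at the sites on which $O$ depends.

\begin{proof}
First take a finite ferromagnet with all $h^1_x>0$. Let $Z_j$ be the integral in \eqref{eq:LY} with the extra factor $\prod_{i\le j}(1+\chi_{r_i})$, for a given sequence $r_1,r_2,\dots$. We claim that, when all the variables have positive real part,
\[
Z_j\neq0\quad\text{and}\quad \re(Z_{j+1}/Z_j)\ge1 .
\]
We know that $Z_0\ne0$. Suppose $Z_j$ has no zeros in this domain. Let $\psi(\zeta)$ be its value when $\zeta$ is added to the variable indexed by $r_{j+1}=(x,\pm)$. Shifting the contour of $\theta_x$ by $\pm\frac i2\log|\zeta|$ shows that the entire function $\psi$ has order at most $1/2$. By Hadamard's theorem $\psi(\zeta)=\psi(0)\prod_n(1-\zeta/\zeta_n)$, and all $\re\zeta_n<0$. Hence $Z_{j+1}/Z_j=1+\psi'(0)/\psi(0)=1-\sum_n1/\zeta_n$ has real part at least $1$. The claim follows by induction.

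Add $sz$, $|s|<2$, to the variables given by $h$. We stay in the domain, so each ratio $R_j(s)=Z_j/Z_{j-1}$ is holomorphic with positive real part. The Schwarz lemma gives $|R_j(1)|\le3|R_j(0)|$. Therefore
\[
\Big|\nu_z\Big(\prod_{i\le j}(1+\chi_{r_i})\Big)\Big|\le3^j\Big|\nu\Big(\prod_{i\le j}(1+\chi_{r_i})\Big)\Big|\le6^j .
\]
Writing $\chi_r=(1+\chi_r)-1$ and expanding bounds a monomial of degree $D$ by $7^D$. The remaining cases follow by taking limits, since Hurwitz's theorem in the variable $s$ keeps the denominator nonzero.
\end{proof}

We write $\mathrm{cum}$ for joint cumulants.

\begin{Lem}\label{Lem:cum}
Let $\nu$ be admissible, with $h_x^1\ge h_*\in(0,1]$ on a finite set $\Lambda$. Let $O,F_1,\dots,F_k$ be polynomials of degree at most $D$. Suppose each $F_j$ depends only on the spins in $\Lambda$ and has influence at most $1$. Then
\[
|\mathrm{cum}_\nu(O,F_1,\dots,F_k)|\le C_{k,D}\,h_*^{-kD}\|O\| .
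\]
\end{Lem}

\begin{proof}
We prove the bound by induction on $k$, for all the complex measures $\nu_z$ with $z$ supported in $\Lambda$ and $|z_r|\le\varrho_k:=2^{-k-2}h_*$. The case $k=0$ is Lemma \ref{Lem:bounded}.

Write $F_k=\sum_ac_a\chi^a$ with nonnegative multi-indices $a=(a_r)$. Since $\partial_z^a$ brings down the factor $\chi^a$, the Leibniz rule gives
\[
\Cov_{\nu_z}(O,\chi^a)=\sum_{0\ne b\le a}\binom ab\,\partial_z^b\nu_z(O)\;\nu_z(\chi^{a-b}).
\]
Apply this with $\nu$ tilted by $\exp(\sum_{j<k}t_jF_j)$, and differentiate once in each $t_j$ at $0$. The desired cumulant equals
\[
\sum_{A\subset\{1,\dots,k-1\}}\ \sum_ac_a\sum_{0\ne b\le a}\binom ab\,\partial_z^b\,\mathrm{cum}_{\nu_z}\big(O,(F_j)_{j\in A}\big)\ \mathrm{cum}_{\nu_z}\big(\chi^{a-b},(F_j)_{j\notin A}\big).
\]
The induction hypothesis bounds both cumulants on the polydisc of radius $2\varrho_k$. So it suffices to prove the following statement. If $g$ is holomorphic and bounded by $1$ on that polydisc, $\max_r|z_r|\le\varrho_k$, and $1\le d\le D$, then
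\[
\sum_{|b|=d}w_b|\partial^bg(z)|\le Ch_*^{-d},\qquad\text{where } w_b=\sum_{a\ge b}\binom ab|c_a| .
\]

The multi-indices $b$ that involve a given site have total weight at most $2^D$. Select a $b$ with the largest $|\partial^bg(z)|$, discard all multi-indices sharing a site with it, and repeat. This produces a family $\cl M$ with disjoint supports such that the sum above is at most $D2^D\sum_{b\in\cl M}|\partial^bg(z)|$.

The homogeneous part of degree $d$ of $\zeta\mapsto g(z+\varrho_k\zeta)$ is bounded by $1$ on the torus $|\zeta_r|=1$. Integrate it against the probability density $\prod_{b\in\cl M}(1+\re(\varepsilon_b\zeta^b))$, with suitable $|\varepsilon_b|=1$. Only the coefficients indexed by $\cl M$ contribute, and we get $\sum_{b\in\cl M}\varrho_k^d|\partial^bg(z)|/b!\le2$.
\end{proof}

\subsection{Linear statistics}

\begin{Lem}\label{Lem:dyadic}
With sums over dyadic intervals, for finitely supported $w$ and $(a_I)$,
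\[
\cl G(w)\le C\sum_I|I|^{\alpha-1}\Big(\sum_{x\in I}w_x\Big)^2,\qquad \cl E\Big(\sum_Ia_I1_I\Big)\le C\sum_I|I|^{1-\alpha}a_I^2 .
\]
In particular, $\cl G(w)\le Cn^{1+\alpha}$ if $|w|\le1$ and $w$ is supported in an interval of length $n$.
\end{Lem}

\begin{proof}
Let $I_\pm$ be the halves of $I$. The Haar functions $\psi_I=|I|^{-1/2}(1_{I_-}-1_{I_+})$, $|I|\ge2$, form an orthonormal basis of $\ell^2(\bb Z)$. By Cauchy--Schwarz,
\[
|I|^{-\alpha}(u\cdot\psi_I)^2\le\sum_{x\in I_-,\,y\in I_+}J_{xy}(u_x-u_y)^2 .
\]
Each pair $x,y$ occurs for at most one $I$, so $\sum_I|I|^{-\alpha}(u\cdot\psi_I)^2\le\cl E(u)$. By duality $\cl G(w)\le\sum_I|I|^\alpha(w\cdot\psi_I)^2$, which gives the first bound.

For the second, let $u_j=\sum_{|I|=2^j}a_I1_I$ and $u=\sum_ju_j$. In the $\ell^2$ norm, $|u_j(\cdot+t)-u_j|\le2\min(1,t2^{-j})^{1/2}|u_j|$. Grouping $t\in[2^k,2^{k+1})$,
\[
\cl E(u)=\sum_{t\ge1}t^{-1-\alpha}|u(\cdot+t)-u|^2\le C\sum_k\Big(\sum_j2^{-(k-j)\alpha/2}\min(1,2^{(k-j)/2})\,2^{-j\alpha/2}|u_j|\Big)^2 .
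\]
The kernel is summable in $k-j$ because $0<\alpha<1$. Young's inequality bounds the right side by $C\sum_j2^{-j\alpha}|u_j|^2$, as required.
\end{proof}

\begin{Lem}\label{Lem:subg}
For finitely supported $w:\bb Z\to\bb R^2$,
\[
\Big\la\exp\sum_xw_x\cdot(S_x-m\ee)\Big\ra\le\exp\Big(\frac{\cl G(w^1)+\cl G(w^2)}{2\beta}\Big).
\]
\end{Lem}

\begin{proof}
For large $h$, Dobrushin's uniqueness condition holds, so the ring measures converge to $\mu_h$. By Lemma \ref{Lem:bounded}, expectations of monomials under the ring and plus measures are holomorphic and uniformly bounded in $h$ on a complex neighborhood of $(0,\infty)$. By Vitali's theorem, the ring measures converge to $\mu_h$ for every $h>0$. Hence \eqref{eq:GD} holds for $\mu_h$, and then for $\mu$. It extends by continuity to all $v\in\ell^1$.

Take $v=(\cl L+\varepsilon)^{-1}w\in\ell^1$. Then $\sum_x(\cl Lv)_x=0$ and $\cl E(v^j)\le\cl G(w^j)$. By \eqref{eq:cluster}, the spectral measure of $S-m\ee$ has no atom at $0$. So $\sum(\cl Lv)_x\cdot S_x\to\sum w_x\cdot(S_x-m\ee)$ in $L^2$ as $\varepsilon\downarrow0$, and Fatou's lemma applies.
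\end{proof}

For $L\ge1$ put
\[
K_j=[jL,(j+1)L),\qquad X_j=\frac1{mL}\sum_{x\in K_j}\sin\theta_x .
\]

\begin{Lem}\label{Lem:gauss}
As $L\to\infty$, $(L^{(1-\alpha)/2}X_j)_j$ converges to $(\xi_j)_j$ in finite-dimensional distributions and in all joint moments.
\end{Lem}

\begin{proof}
Take finitely many reals $c_j$, and set
\[
v=L^{-(1+\alpha)/2}\sum_jc_j1_{K_j},\qquad U=m^{-1}\sum_xv_x\sin\theta_x,\qquad \sigma^2=\Var\sum_jc_j\xi_j .
\]
By \eqref{eq:green} and polarization, $\cl G(v)/(\beta m^2)\to\sigma^2$. Let $u=(\beta m^2)^{-1}(\cl L+\varepsilon)^{-1}v$, with $\varepsilon=\varepsilon(L)>0$ so small that $u\cdot v\to\sigma^2$. The Fourier representation gives
\[
\beta m^2\cl E(u)\le u\cdot v,\qquad \sup_x|u_x|\le CL^{(\alpha-1)/2},\qquad\sum_x(u_{x+t}-u_x)^2\le Ct^2L^{-\alpha}.
\]
By the last bound, pairs at bounded distance contribute $o(1)$ to $\cl E(u)$. So \eqref{eq:ward}, \eqref{eq:T} and \eqref{eq:cluster} yield
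\[
\la T(u)^2\ra=\la\partial_uT(u)\ra\le\sigma^2+o(1),\qquad\la UT(u)\ra=u\cdot v=\sigma^2+o(1).
\]
Lemma \ref{Lem:subg} gives $\la U^2\ra\le\sigma^2+o(1)$. Hence $\|U-T(u)\|_2\to0$.

Since $|u_xv_x|\le C/L$, Lemmas \ref{Lem:dyadic} and \ref{Lem:subg} show that $\partial_uU=m^{-1}\sum u_xv_x\cos\theta_x\to\sigma^2$ in $L^2$. As in Stein's method, \eqref{eq:ward} now gives
\[
\frac d{dt}\la e^{itU}\ra=-t\sigma^2\la e^{itU}\ra+o(1)
\]
locally uniformly in $t$. So $U\Rightarrow N(0,\sigma^2)$. The moments converge by Lemma \ref{Lem:subg}.
\end{proof}

\subsection{Noisy block spins}\label{Sec:block}

Let $N$ be a large power of two and $\Lambda=[0,N)$. Let $\ell_0$ be the least power of two with $\ell_0\ge(\log N)^{8/(1-\alpha)}$. Fix a power of two $\ell\in[\ell_0,N]$, and divide $\Lambda$ into blocks $\Lambda_i$ of length $\ell$. Define
\[
M_i=\frac1\ell\sum_{x\in\Lambda_i}S_x,\qquad\tau=\beta\ell^{1-\alpha},\qquad Y_i=M_i+\tau^{-1/2}\eta_i,
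\]
where the $\eta_i$ are standard Gaussian vectors in $\bb R^2$, independent of each other and of $\theta$. We use $\E$ and $\bb P$ on the enlarged probability space. Up to a constant, the Lebesgue density of $Y$ is $e^{-V}$, where
\[
V(Y)=-\log\Big\la\exp\Big(-\frac\tau2\sum_i|Y_i-M_i|^2\Big)\Big\ra .
\]

Write $Y_i=r_in_i$ with $n_i=(\cos\varphi_i,\sin\varphi_i)$, and regard functions of $Y$ as functions of $y=(r,\varphi)$. Let $y_*$ be the point where all $r_i=m$ and all $\varphi_i=0$. Put
\[
\delta=\ell^{-(1-\alpha)/4}\le(\log N)^{-2},\qquad Q=\{y:|y-y_*|_\infty\le\delta\}.
\]
By Lemmas \ref{Lem:dyadic} and \ref{Lem:subg},
\begin{equation}\label{eq:bad}
\bb P(Y\notin Q)\le CN\exp(-c\ell^{(1-\alpha)/2})\le CN\exp(-c(\log N)^4).
\end{equation}
The event $Y\notin Q$ therefore contributes a negligible amount to the expectation of anything bounded by a power of $N$. We use this without further comment.

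Let $\la\cdot\ra_y$ denote the conditional law of $\theta$ given $y$. The conditioning lowers each coupling inside a block by $\tau/\ell^2=\beta\ell^{-1-\alpha}\le\beta J_{xy}$, and it adds the field $\beta\ell^{-\alpha}Y_i$ on $\Lambda_i$. Thus
\begin{equation}\label{eq:adm}
\text{for }y\in Q,\ \la\cdot\ra_y\text{ is admissible, with }h_x^1\ge c\ell^{-\alpha}\text{ on }\Lambda .
\end{equation}

Identify a vector $u=(u_i)$ with the function equal to $u_i$ on $\Lambda_i$ and to $0$ outside $\Lambda$. Let $D_u=\sum_iu_i\,\partial/\partial\varphi_i$. The quantity $|Y_i-M_i|$ does not change when $Y_i$ and the spins of $\Lambda_i$ are rotated together. Hence \eqref{eq:ward} gives, for polynomials $F$,
\begin{equation}\label{eq:deriv}
\frac{\partial V}{\partial r_i}=\tau\big(r_i-n_i\cdot\la M_i\ra_y\big),\qquad D_uV=\la T(u)\ra_y,\qquad D_u\la F\ra_y=\la\partial_uF\ra_y-\Cov_y(F,T(u)).
\end{equation}

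Let $\cl D$ be the set of dyadic intervals $I\subset\Lambda$ with $|I|\ge\ell$. Define a positive definite matrix $\Gamma$ on vectors $v=(v^r,v^\varphi)$ by
\[
v\cdot\Gamma v=\tau^{-1}\sum_i(v_i^r)^2+\sum_{I\in\cl D}|I|^{\alpha-1}\Big(\sum_{i:\Lambda_i\subset I}v_i^\varphi\Big)^2 .
\]
For an angular vector $u=\Gamma v$, the second bound of Lemma \ref{Lem:dyadic} reads $\cl E(u)\le Cu\cdot\Gamma^{-1}u$. With \eqref{eq:T} and \eqref{eq:deriv}, this gives for every $y$
\begin{equation}\label{eq:upper}
D_u^2V+\Var_yT(u)=\la\partial_uT(u)\ra_y\le Cu\cdot\Gamma^{-1}u .
\end{equation}

\begin{Lem}\label{Lem:convex}
For large $N$, the Hessian $A(y)$ of $V$ in the coordinates $y$ satisfies $A(y)\ge c\Gamma^{-1}$ on $Q$.
\end{Lem}

\begin{proof}
All $o(1)$ terms below are uniform in $\ell\in[\ell_0,N]$ as $N\to\infty$.

\emph{Step 1: the Hessian is almost constant on $Q$.} Apply Lemma \ref{Lem:bounded} to $\la\cdot\ra_{y_*}$. There is $c_0>0$ such that $\la O\ra_y$ extends holomorphically to the complex polydisc $|y-y_*|_\infty<2c_0$, where it is bounded by $7^D\|O\|$.

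By \eqref{eq:deriv}, the components of $\Gamma\nabla V$ are
\[
r_i-n_i\cdot\la M_i\ra_y\qquad\text{and}\qquad\sum_{I\in\cl D,\ I\supset\Lambda_i}|I|^{\alpha-1}\la T(1_I)\ra_y .
\]
By \eqref{eq:T}, each is bounded by $C\log N$ on the polydisc. Their gradients are the rows of $\Gamma A$. Cauchy's estimates, in arbitrary directions of supremum norm one, show that for $y\in Q$ each row of $\Gamma(A(y)-A(y_*))$ has $\ell^1$ norm at most $C\delta\log N=o(1)$.

This bounds the spectral radius of the matrix. It is similar to the symmetric matrix $\Gamma^{1/2}(A(y)-A(y_*))\Gamma^{1/2}$. Therefore
\begin{equation}\label{eq:const}
-o(1)\Gamma^{-1}\le A(y)-A(y_*)\le o(1)\Gamma^{-1},\qquad y\in Q .
\end{equation}
Since $V$ is even in $\varphi$, the matrix $A(y_*)$ has no entries coupling $r$ with $\varphi$. It remains to bound its two diagonal blocks from below.

\emph{Step 2: the radial block.} Let $G_i(y)=\la M_i^1\ra_y$. We first show that
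\begin{equation}\label{eq:max}
G_i(y)\le m+o(1)\quad\text{for real $y$ with }|y-y_*|_\infty\le c_0 .
\end{equation}
Given the spins outside $\Lambda_i$, the law of those inside has density at most $e^{C\ell^{1-\alpha}}$ with respect to the plus measure in $\Lambda_i$ with zero field. Let $m_{\ell,h}$ be the mean of $M_i^1$ under the plus measure in $\Lambda_i$ with field $h>0$. Jensen's inequality and the convexity of the log-partition function in $h$ give
\[
h\ell\,G_i(y)\le\log\la e^{h\ell M_i^1}\ra_y\le C\ell^{1-\alpha}+h\ell\,m_{\ell,h}.
\]
By the monotonicity recalled in Section \ref{Sec:model}, $\lim_{h\downarrow0}\lim_{\ell\to\infty}m_{\ell,h}=m$. This proves \eqref{eq:max}.

On the other hand, $\E G_i(Y)=m$, and $G_i$ varies by $O(\delta)$ on $Q$. So $G_i(y_*)=m+o(1)$, which means that $G_i$ nearly attains its maximum at $y_*$. For real $w$ with $|w|_\infty\le1$ and $0<t\le c_0$, Taylor's formula and Cauchy's estimates give
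\[
t\,w\cdot\nabla G_i(y_*)\le o(1)+Ct^2 .
\]
Hence $\nabla G_i(y_*)$ has $\ell^1$ norm $o(1)$, uniformly in $i$. The radial block of $A(y_*)$ is the symmetric matrix with entries $\tau(1_{\{i=j\}}-\partial G_i/\partial r_j)$. It is therefore at least $\tau/2$ times the identity.

\emph{Step 3: the angular block.} We use the Cram\'er--Rao argument. Fix an angular vector $u$, and put $v=\Gamma^{-1}u$, $s=u\cdot v$ and $U=\sum_iv_iY_i^2$, where $Y_i^2$ is the second component of $Y_i$. Integration by parts in $\varphi$ gives
\[
\E[U\,D_uV]=\E[D_uU]=ms,\qquad\E[(D_uV)^2]=\E[D_u^2V].
\]
Apply Lemmas \ref{Lem:subg} and \ref{Lem:dyadic} to the function equal to $v_i/\ell$ on $\Lambda_i$. The dyadic intervals shorter than $\ell$ or longer than $N$ contribute geometric series, and the Gaussian noise contributes $\tau^{-1}\sum v_i^2$. We obtain $\E U^2\le Cv\cdot\Gamma v=Cs$.

By Cauchy--Schwarz, $\E[D_u^2V]\ge cs$. By \eqref{eq:upper} and \eqref{eq:bad}, the event $Y\notin Q$ contributes at most $o(1)s$ to this expectation. Now \eqref{eq:const} gives $u\cdot A(y_*)u\ge(c-o(1))s$.
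\end{proof}

The Jacobian of polar coordinates adds the convex function $-\sum\log r_i$ to $V$. So \eqref{eq:BL} holds, with the matrix $C\Gamma$, for the law of $y$ conditioned on $Q$.

We will also compare two block lengths. Let $Y'$ be the observation with block length $\ell'\in[\ell_0,\ell/2]$, and let $\widehat M_i$ be the average of the $Y'_j$ over the smaller blocks contained in $\Lambda_i$. We can realize $Y$ as
\[
Y_i=\widehat M_i+\hat\tau^{-1/2}\hat\eta_i,\qquad\hat\tau=\tau/(1-(\ell'/\ell)^\alpha)\le C\tau,
\]
with new independent standard Gaussian vectors $\hat\eta_i$. The pair $(\theta,Y)$ has the same law as before, and $\theta\to Y'\to Y$ is a Markov chain. On functions of $Y'$, the symbol $\partial_I$ denotes the derivative under rotation of the $Y_j'$ whose blocks lie in $I$.

\begin{Lem}\label{Lem:grad}
Let $F$ be a real polynomial, and let $G=F$ or $G=\E[F\mid Y']$. Put $\bar G=\E[G\mid Y]$. Then on $Q$,
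\[
\nabla\bar G\cdot\Gamma\nabla\bar G\le C\,\Var(G\mid Y)+C\sum_{I\in\cl D}|I|^{\alpha-1}\E[\partial_IG\mid Y]^2 .
\]
\end{Lem}

\begin{proof}
If $G=F$, set $\widehat M=M$ and $\hat\tau=\tau$. In both cases, rotating all the variables together as in \eqref{eq:deriv} shows that the derivative of $\bar G$ in a direction $w=(\rho,u)$ is
\[
w\cdot\nabla\bar G=\E[\partial_uG\mid Y]-\Cov(G,T(u)\mid Y)+\Cov(G,R\mid Y),\qquad R=\hat\tau\sum_i\rho_i\,n_i\cdot\widehat M_i .
\]
The second derivative of $V$ in the direction $\rho$ is $\hat\tau|\rho|^2-\Var(R\mid Y)$. On $Q$ we have $A\ge0$. This and \eqref{eq:upper} give
\[
\Var(R\mid Y)+\Var(T(u)\mid Y)\le Cw\cdot\Gamma^{-1}w .
\]
By the definition of $\Gamma$, we also have $\E[\partial_uG\mid Y]^2\le(u\cdot\Gamma^{-1}u)\sum_{I\in\cl D}|I|^{\alpha-1}\E[\partial_IG\mid Y]^2$. Apply Cauchy--Schwarz to the two covariances and take $w=\Gamma\nabla\bar G$.
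\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:poinc}]
We may assume that $N$ is large and that $F$ has no constant term, so $\|F\|\le N$. Take $\ell=\ell_0$ and $\bar F=\E[F\mid Y]$. By \eqref{eq:adm} and Lemma \ref{Lem:cum}, on $Q$ the $k$th conditional cumulant of $F$ is at most $C_kN\ell^{(k-1)D}$ in absolute value. Using $k=2$ and $k=4$, we get $\|F-\bar F\|_q^2\le CN(\log N)^C$.

For $\bar F$, combine \eqref{eq:BL} with Lemma \ref{Lem:grad}. The conditional variance is at most $CN\ell^D$ on $Q$. The inequalities of Minkowski and Jensen bound the $L^{q/2}$ norm of the remaining term by $C\sum_I|I|^{\alpha-1}\|\partial_IF\|_q^2$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}(a) and (c)}

For $p\ge0$, let $\cl P_p$ be the space of local observables with $g_f^{(k)}(0)=0$ for all $0\le k<p$. A centered observable of rank $p$ belongs to $\cl P_p$, and one of rank $\infty$ belongs to every $\cl P_p$. After a translation, we assume that $f$ depends only on sites $x\ge0$.

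Let $f'=\sum_x\partial f/\partial\theta_x$. Then $g_{f'}=g_f'$, so $f\in\cl P_p$ implies $f'\in\cl P_{p-1}$. For intervals $I$ and $K$,
\begin{equation}\label{eq:local}
\partial_I\big(f(K)\big)=f'(I\cap K)+O(1),
\end{equation}
because only boundedly many translates of $f$ straddle an endpoint of $I$.

\begin{Lem}\label{Lem:mom}
Let $f\in\cl P_p$ and $n\ge2$. Then $\|f([0,n))\|_4^2$ is at most $Cn^{2H_p}$ if $p(1-\alpha)<1$, and at most $Cn(\log n)^C$ otherwise.
\end{Lem}

\begin{proof}
The case $p=0$ is trivial, since $H_0=1$. Let $p\ge1$, and let $b(r)$ be the asserted bound for $f'$ on intervals of length $r$, with $b(1)=C$. The polynomial $f([0,n))$ is centered, has bounded influence, and depends on a window $[0,N)$ with $N\le Cn$. Theorem \ref{Thm:poinc} and \eqref{eq:local} give
\[
\|f([0,n))\|_4^2\le CN\sum_{r=2^j\le N}r^{\alpha-2}b(r)+CN(\log N)^C .
\]
The summand is $Cr^{1-p(1-\alpha)}$ if $(p-1)(1-\alpha)<1$, and it is at most $Cr^{\alpha-1}(\log2r)^C$ otherwise. The lemma follows by induction.
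\end{proof}

This proves part (c). The next lemma is the reduction principle for the chain. In it, $L$ runs over powers of two, and $v_L=L^{\alpha-1}\E\xi_0^2$.

\begin{Lem}\label{Lem:red}
Let $f\in\cl P_p$ with $p(1-\alpha)<1$, and put
\[
R_{k,L}(f)=f([0,kL))-\frac{g_f^{(p)}(0)}{p!}\,L\sum_{0\le j<k}\He_p(X_j;v_L).
\]
Then $\limsup_{L\to\infty}L^{-2H_p}\|R_{k,L}(f)\|_2^2\le Ck$ for all $k\ge1$, with $C$ independent of $k$.
\end{Lem}

\begin{proof}
For $p=0$, apply Lemma \ref{Lem:mom} to $f-\la f\ra\in\cl P_1$; the upper limit is zero. Now let $p\ge1$, write $R=R_{k,L}(f)$, and assume the result for $p-1$.

By Lemma \ref{Lem:gauss}, $\la R\ra=o(L^{H_p})$. The polynomial $R$ has bounded degree and influence. For large $L$ it depends on a window $[0,N)$ with $N\le4kL$. We apply Theorem \ref{Thm:poinc}, whose last term is $o(L^{2H_p})$. By \eqref{eq:local},
\[
\partial_IR=f'(I\cap[0,kL))-\frac{g_f^{(p)}(0)}{(p-1)!}\sum_{0\le j<k}\He_{p-1}(X_j;v_L)\sum_{x\in I\cap K_j}\frac{\cos\theta_x}m+O(1).
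\]

Suppose $|I|<L$. Then $I$ meets only one $K_j$, and Lemmas \ref{Lem:mom} and \ref{Lem:gauss} give
\[
\|\partial_IR\|_2^2\le C|I|^{2H_{p-1}}+C|I|^2L^{-(p-1)(1-\alpha)}\le C|I|^{2H_{p-1}}.
\]
These intervals contribute at most $CN\sum_{r=2^j<L}r^{1-p(1-\alpha)}\le CkL^{2H_p}$.

Suppose $|I|=2^iL$ with $i\ge0$. Then $I\cap[0,kL)$ is a union of $k'\le2^i$ consecutive intervals $K_j$. By Lemma \ref{Lem:subg}, $\sum_{x\in K_j}\cos\theta_x/m=L+o(L)$ in $L^4$. So $\partial_IR$ equals a translate of $R_{k',L}(f')$, up to an error $o(L^{H_{p-1}})$ in $L^2$. The induction hypothesis gives
\[
\limsup_{L\to\infty}L^{-2H_p}|I|^{\alpha-1}\|\partial_IR\|_2^2\le C2^{i(\alpha-1)}2^i .
\]
There are at most $4k2^{-i}$ such intervals. Summing over the finitely many $i$ gives at most $Ck\sum_i2^{i(\alpha-1)}\le Ck$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}(a)]
Fix $b\ge1$. For large $n$, let $L$ be the power of two with $\lambda=n/L\in[b,2b)$. By Lemmas \ref{Lem:mom} and \ref{Lem:red}, for each $t\in[0,1]$ the variable $n^{-H_p}f([0,\lfloor nt\rfloor))$ differs from
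\begin{equation}\label{eq:approx}
g_f^{(p)}(0)\,\frac{\lambda^{-H_p}}{p!}\sum_{0\le j<\lfloor\lambda t\rfloor}\He_p\big(L^{(1-\alpha)/2}X_j;\E\xi_0^2\big)
\end{equation}
by an error whose $L^2$ norm has upper limit at most $Cb^{1/2-H_p}$ as $n\to\infty$.

The sum involves at most $2b$ variables. By Lemma \ref{Lem:gauss}, we may replace $L^{(1-\alpha)/2}X_j$ by $\xi_j$ in \eqref{eq:approx}, with an error in law that vanishes as $n\to\infty$. Now let $b\to\infty$, and use \eqref{eq:DMT} and $H_p>1/2$. This proves convergence of the finite-dimensional distributions. The argument applies simultaneously to finitely many observables.

Finally, $\la f(I)^2\ra\le C|I|^{2H_p}$ for intervals $I$, and $2H_p>1$. Tightness follows from the usual moment criterion \cite[Theorem 13.5]{Bil}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}(b)}\label{Sec:clt}

Fix a finite $p$ with $p(1-\alpha)>1$ and $f\in\cl P_p$. Let $D\ge2$ bound the degree of $f$. We consider sums $F=\sum_jc_jf(I_j)$, with finitely many fixed coefficients $c_j$ and disjoint intervals $I_j\subset[0,n)$. Let $\Lambda=[0,N)$ be the smallest window, with $N$ a power of two, containing the sites on which $f([0,n))$ depends. By Lemma \ref{Lem:mom} and \eqref{eq:local}, there is $\varepsilon>0$ such that
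\begin{equation}\label{eq:tail}
\sum_{I\subset\Lambda\text{ dyadic},\ |I|\ge\ell}|I|^{\alpha-1}\|\partial_IF\|_2^2\le CN\ell^{-\varepsilon}\qquad\text{for all }\ell\ge1 .
\end{equation}

\emph{Step 1: coarse observations carry little variance.} Let $\ell_{k+1}=\ell_k^{4D}$, starting from $\ell_0$. Let $k_*$ be the last index with $\ell_{k_*}\le\exp(\sqrt{\log N})$. Then $k_*\ge c\log\log N$. Let $s_k$ be the variance of the conditional expectation of $F$ given the observation with block length $\ell_k$.

For $k<k_*$, take $\ell'=\ell_k$, $\ell=\ell_{k+1}$ and $G=\E[F\mid Y']$. By the Markov property, $\Var\,\bar G=s_{k+1}$ and $\E\,\Var(G\mid Y)=s_k-s_{k+1}$. By \eqref{eq:deriv} at block length $\ell'$,
\[
\partial_IG=\E[\partial_IF\mid Y']-\Cov(F,T(1_I)\mid Y').
\]
Use Lemma \ref{Lem:cum} with $O=T(1_I)$, together with \eqref{eq:T} and \eqref{eq:adm}. This gives
\[
\|\partial_IG\|_2^2\le2\|\partial_IF\|_2^2+C|I|^{2-2\alpha}\ell_k^{2\alpha D}.
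\]
Multiply by $|I|^{\alpha-1}$ and sum over $I\in\cl D$. The second term contributes at most $CN\ell^{-\alpha}\ell_k^{2\alpha D}=CN\ell^{-\alpha/2}$. Thus \eqref{eq:BL}, Lemma \ref{Lem:grad} and \eqref{eq:tail} yield
\[
s_{k+1}\le C(s_k-s_{k+1})+CN(\log N)^{-c}.
\]
Moving $s_{k+1}$ to the left, we get $s_{k+1}\le\vartheta s_k+CN(\log N)^{-c}$ with a fixed $\vartheta<1$. Iterate $k_*$ times. From now on take $\ell=\ell_{k_*}=N^{o(1)}$ and $\bar F=\E[F\mid Y]$. We have shown that
\begin{equation}\label{eq:small}
\Var\,\bar F\le C(\log n)^{-c}(\Var F+n).
\end{equation}

\emph{Step 2: disjoint sets nearly decouple.} Let $I\subset[0,n)$ be an interval and $K\subset[0,n)\setminus I$. We claim that
\begin{equation}\label{eq:cut}
|\Cov_y(f(I),f(K))|\le C\ell^{2D}|I|^{1-\alpha},\qquad y\in Q .
\end{equation}
Remove from $f(I)$ the translates of $f$ that involve a site outside $I$, and from $f(K)$ those that involve a site in $I$. There are boundedly many of them. By Lemma \ref{Lem:cum}, the covariance changes by at most $C\ell^D$. Call the resulting polynomials $F_1$ and $F_2$.

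In the measure $\la\cdot\ra_y$, multiply all couplings between $I$ and $\bb Z\setminus I$ by $t\in[0,1]$. The measure remains admissible, with the same field. At $t=0$, the variables $F_1$ and $F_2$ are independent. The derivative of their covariance in $t$ is $\mathrm{cum}(O,F_1,F_2)$, where $O$ is the interaction between $I$ and its complement. Since $\|O\|\le C|I|^{1-\alpha}$, Lemma \ref{Lem:cum} gives \eqref{eq:cut}.

\emph{Step 3: the variance converges.} Put $w(n)=1+n^{-1}\la f([0,n))^2\ra$. Suppose $k$ is large and $k^3\le n\le k^9$. Divide $[0,n)$ into intervals of length $k$ and one shorter interval. Use \eqref{eq:cut} and $\E\,\Var(f(I)\mid Y)\le\Var f(I)$ to get
\[
\E\,\Var\big(f([0,n))\mid Y\big)\le n(w(k)-1)+Ck^2+Cn\ell^{2D}k^{-\alpha}.
\]
The last two terms are at most $Cn^{1-c}$. Together with \eqref{eq:small}, this gives
\[
w(n)\le(1+C(\log k)^{-c})\,w(k).
\]
Any $n\ge k^3$ can be reached by such steps through $k,k^3,k^9,\dots$. Since $\sum_j(3^j\log k)^{-c}\le C(\log k)^{-c}$, we obtain
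\[
\sup_{n\ge k^3}w(n)\le(1+C(\log k)^{-c})\,w(k).
\]
Hence $w$ is bounded and $\limsup w\le\liminf w$. So $\sigma_f^2$ exists and is finite.

\emph{Step 4: finite-dimensional distributions.} Take $I_j=[\lfloor nt_{j-1}\rfloor,\lfloor nt_j\rfloor)$ with $0=t_0<t_1<\dots\le1$, and put $\sigma^2=\sigma_f^2\sum_jc_j^2(t_j-t_{j-1})$. By Step 3 and \eqref{eq:small}, $\|\bar F\|_2=o(\sqrt n)$, and the same holds for the conditional expectation of each $f(I_j)$. Let $\Phi(y)=\Var_yF$. Then Step 3 and \eqref{eq:cut} give $\E\Phi=\sigma^2n+o(n)$.

Each partial derivative of $\Phi$ on $Q$ has the form $\tau\,\mathrm{cum}_y(O,F,F)$, where $O$ is a bounded multiple of a component of some $M_i$. By Lemma \ref{Lem:cum}, it is at most $N^{o(1)}$ in absolute value. Therefore $\nabla\Phi\cdot\Gamma\nabla\Phi\le N^{1+\alpha+o(1)}$, and \eqref{eq:BL} shows that $\Phi/n\to\sigma^2$ in $L^2$.

By Lemma \ref{Lem:cum} again, each conditional cumulant of $F$ of order $k\ge3$ is at most $N^{1+o(1)}=o(n^{k/2})$ on $Q$. So all conditional moments of $(F-\bar F)/\sqrt n$ converge in probability to those of $N(0,\sigma^2)$. It follows that $F/\sqrt n\Rightarrow N(0,\sigma^2)$. The Cram\'er--Wold device gives convergence of the finite-dimensional distributions.

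\emph{Step 5: tightness.} Let $F=f([0,n))$. The bounds on $\Phi$ and on the fourth conditional cumulant give $\|F-\bar F\|_4\le C\sqrt n$. By \eqref{eq:small} and Lemma \ref{Lem:mom},
\[
\|\bar F\|_2\le C\sqrt n\,(\log n)^{-c},\qquad\|\bar F\|_4\le C\sqrt n\,(\log n)^{C}.
\]
H\"older's inequality then gives $\|\bar F\|_q\le C\sqrt n$ for some fixed $q\in(2,4)$. Hence $\la|f(I)|^q\ra\le C|I|^{q/2}$ for all intervals $I$. Since $q/2>1$, tightness follows from \cite[Theorem 13.5]{Bil}. \qed

\end{document}
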